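\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\Pc{\mathcal{P}}
\def\Qc{\mathcal{Q}}
\def\OPT{\mathrm{OPT}}
\def\bias{\mathrm{bias}}

\title[Optimal polynomial intersection over prime fields]{The worst-case value of optimal polynomial intersection over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the worst-case value of the optimal polynomial intersection problem over prime fields: for any fixed positive rate and list density, every sufficiently long instance has a polynomial satisfying all the constraints. For arbitrary MDS codes, a covering bound of Jamison--Bruen type gives the same conclusion when rate and density add up to more than one.
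\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $A\subseteq\F_p$ have $n$ points, and let $\Pc_k$ be the space of polynomials over $\F_p$ of degree less than $k$. Their evaluations on $A$ form a Reed--Solomon code of rate
$$R=k/n\,.$$
Given a list $S_a\subseteq\F_p$ for each $a\in A$, the \emph{optimal polynomial intersection} problem asks for an $f\in\Pc_k$ with $f(a)\in S_a$ for as many $a$ as possible. Its worst-case value at density $\rho$ is
$$
\OPT=\min_{|S_a|\geq\rho p}\ \max_{f\in\Pc_k}\ \frac1n\,|\{a\in A: f(a)\in S_a\}|\,.
$$
The same definition makes sense for any linear MDS code. The problem is a form of list recovery with very large lists, and it has been much studied as a candidate for quantum advantage.

The algorithm of Jordan et al.\ \cite{DQI} shows that, for $R/2+\rho\leq1$,
\begin{equation}\label{eq:scl}
\OPT\geq\left(\sqrt{(1-\rho)R/2}+\sqrt{\rho(1-R/2)}\right)^2-o(1)\,.
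\end{equation}
For $\rho=1/2$ this ``semicircle law'' reaches $1$ only at $R=1$. Sun and Wootters \cite[Question 1.2]{SW1} asked for the true asymptotic value of $\OPT$. For $\rho\sim1/2$ they improved \eqref{eq:scl} when $0.6225\leq R<1$, and proved
\begin{equation}\label{eq:sw}
\OPT=1-o(1)\quad\text{for } R\geq0.7496\,.
\end{equation}
At the same density, Horinaga and Yamakawa \cite{HY} obtained
\begin{equation}\label{eq:hy}
\OPT=1\quad\text{for } R>0.7158 \text{ and large } n\,.
\end{equation}
These three bounds hold for all MDS codes over prime fields.

For Reed--Solomon codes, further progress followed the discovery that they can be list decoded up to capacity over prime fields \cite{BCPZZ,Jer}. See \cite{SW2} for the present problem, and \cite{Ng,ZWK}, which reach rates below $1/2$, for the related leakage problem of \cite{BDIR}. As far as we know, the value of $\OPT$ at small rates has remained open.

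Here we answer the question of Sun and Wootters over prime fields. For all fixed $R,\rho>0$, and for every evaluation set,
\begin{equation}\label{eq:new}
\OPT=1\quad\text{for large } n\,.
\end{equation}
We also determine the number of perfect solutions asymptotically. For general MDS codes, we lower the constant in \eqref{eq:hy} to $1/2$.

Our starting point for MDS codes is the method used by Della Fiore and Dalai \cite{DFD} for linear hash codes. They find codewords that avoid forbidden symbols by viewing the symbols as hyperplanes and applying the covering bounds of Jamison and Bruen. They then iterate, each time puncturing to the coordinates which still matter, until the rate is too high for any obstruction to survive. Section~\ref{sec:cover} adapts the covering step. Section~\ref{sec:general} proves \eqref{eq:new} by analytic estimates and an iterated puncturing that loosely resembles theirs.

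\section{A covering argument for $R+\rho>1$}\label{sec:cover}

The tool used in \cite{DFD} is Bruen's extension of a bound of Jamison \cite{Jam}.

\begin{lemma}[\cite{Bru}]
If a multiset of affine hyperplanes of $\F_q^k$ misses the origin and covers every other point at least $t\geq1$ times, then it has at least $(q-1)(k+t-1)$ members.
\end{lemma}

The uncovered point plays the role of a known solution, and our problem provides none. Over a prime field, general position can replace it. The proof combines Bruen's argument with differentiation, in the spirit of Blokhuis's theorem on planar blocking sets \cite{Blo}.

\begin{theorem}\label{thm:cover}
Let $\ell_1,\dots,\ell_n$, $n\geq k$, be linear forms on $\F_p^k$, any $k$ of which are independent, and let $B_i\subsetneq\F_p$. If the hyperplanes $\{\ell_i=b\}$, $b\in B_i$, cover every point at least $t\geq1$ times, then
$$\sum_{i=1}^n(|B_i|+1)\geq p(k+t-1)+2\,.$$
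\end{theorem}
\begin{proof}
Let $I=(x_1^p,\dots,x_k^p)$. Expand $\prod_i\prod_{b\in B_i}(\ell_i-b)$ as $\sum_\alpha c_\alpha\prod_j(x_j^p-x_j)^{\alpha_j}$, where each $c_\alpha$ has degree less than $p$ in every variable. The product vanishes to order $t$ everywhere, so $c_\alpha=0$ for $|\alpha|<t$, by induction on $|\alpha|$. Taking terms of top degree gives $\prod_i\ell_i^{|B_i|}\in I^t$.

Let $F=\prod_i\ell_i^{b_i}$ be a minimal divisor of this product lying in $I^t$. Fix $i$ with $b_i>0$, so that $G=F/\ell_i\notin I^t$. For a set $J$ of $k-1$ indices other than $i$, let $v_J\neq0$ be a common zero of the $\ell_j$, $j\in J$, and put $\pi_J=\prod_{j\notin J\cup\{i\}}\ell_j$. The derivative of $F$ in the direction $v_J$ satisfies
$$\pi_J\,\partial_{v_J}F\equiv b_i\,\ell_i(v_J)\,\pi_JG\pmod F\,.$$
Since $I^t$ is closed under differentiation, $0<b_i<p$ and $\ell_i(v_J)\neq0$, we get $\pi_JG\in I^t$. Now $\pi_J(v_{J'})\neq0$ exactly when $J=J'$. Hence the $\binom{n-1}{k-1}$ forms $\pi_J$ are independent, and they span all forms of degree $n-k$. So $G$ times any monomial of degree $n-k$ lies in $I^t$.

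Every monomial outside $I^t$ divides a monomial outside $I^t$ of degree $p(t-1)+(p-1)k$. It follows that $\deg G+n-k>p(t-1)+(p-1)k$, which gives the claim.
\end{proof}

\section{General case $R,\rho>0$}\label{sec:general}

Adding a codeword of low weight leaves the constraints outside its support unchanged. By the Cauchy--Schwarz inequality, this lets us puncture the code to that support, and after boundedly many rounds the rate is $1$. Retracing these rounds will show that only polynomial phases can obstruct a solution. We then prove that there are too few such obstructions to matter.

Fix $R>0$. In this section $n$ is large, $p\geq n$, $Rn\leq k\leq n$, and $A\subseteq\F_p$ has \emph{at most} $n$ points. Constants and the terms $O(\cdot)$, $o(\cdot)$ depend only on the parameters declared fixed. A subset of a vector space is \emph{dense} if its relative size is at least $\epsilon^n$ for a constant $\epsilon>0$. A function $g:\F_p\to\mathbb C$ is \emph{bounded} if $|g|\leq1$.

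Put $\chi(x)=e^{2\pi ix/p}$ and $Z_T=\prod_{a\in T}(X-a)$. Let $\Qc_s$ be the space of polynomials of degree at most $s$ with no constant term, and define
$$
\hat g(P)=\E_x\,g(x)\chi(-P(x)),\quad \|g\|_s=\max_{P\in\Qc_s}|\hat g(P)|,\quad
\Lambda_A(g)=\E_{f\in\Pc_k}\prod_{a\in A}g_a(f(a))\,.
$$

For $y\in\F_p^A$ and a polynomial $u$, write $uy=(u(a)y_a)_a$ and $\langle y,u\rangle=\sum_ay_au(a)$. We say that $y$ has \emph{order} $D$ if there is a polynomial $v\neq0$ with $\deg v\leq r$ such that
$$\langle y,vu\rangle=0\quad\text{whenever }\deg u<D-r\,.$$
Here $r=o(n)$ is a fixed function, always $O(n/\log n)$ in our applications, which may increase from one step to the next. We will use three immediate facts.
\begin{itemize}
\item A sum or difference of boundedly many vectors of order $D$ has order $D$.
\item If $y$ has order $D$, then $uy$ has order $D-\deg u$.
\item If $uy$ has order $D$, with $u\neq0$ and $\deg u=o(n)$, then so does $y$.
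\end{itemize}

The known results that we need are collected in the next lemma.

\begin{lemma}\label{lem:tools}
\begin{enumerate}
\item[(a)] \emph{(Weil; see \cite{LN})} If $0\neq P\in\Qc_s$ and $s<p$, then $|\E_x\chi(P(x))|\leq s/\sqrt p$.
\item[(b)] \emph{(\cite{RBG})} Over any field, $m$ polynomials of degree at most $D$ in $t$ variables have at most $\binom{mD+t}{t}$ zero patterns.
\item[(c)] \emph{(\cite[\S1.3]{IK})} For every finite sequence over a field there is a $\varrho$ such that each $l\times l'$ Hankel matrix formed from the whole sequence has rank $\min(l,l',\varrho)$.
\item[(d)] \emph{(Balog--Szemer\'edi--Gowers and Pl\"unnecke; see \cite{TV})} For $c>0$ there is a $K$ with the following property. A set of at most $p$ points of $\F_p^2$ with at least $cp^3$ solutions of $z_1+z_4=z_2+z_3$ contains a set $\Gamma$ with $|\Gamma|\geq p/K$ whose $j$-fold sumsets satisfy $|j\Gamma|\leq K^j|\Gamma|$.
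\item[(e)] \emph{(\cite{GMT})} For independent random variables in a finite abelian group let $\mathrm d(U,U')=H(U-U')-\frac12H(U)-\frac12H(U')$, where $H$ is entropy. There is an absolute $\epsilon_0>0$ such that, if $\mathrm d(U,U')\leq\epsilon_0$, then $\mathrm d(U,U_V)\leq12\,\mathrm d(U,U')$ with $U_V$ uniform on some subgroup $V$.
\end{enumerate}
\end{lemma}

We first count vectors of linear order. The proof is the hidden derivative method of \cite{BCPZZ,Jer}. We give the details because we need it for rational functions.

\begin{lemma}\label{lem:few}
Fix $\kappa>0$ and $L$. If $\Gamma_a\subseteq\F_p$ and $|\Gamma_a|\leq L$, then $\prod_{a\in A}\Gamma_a$ contains at most $e^{o(n)}$ vectors of order $\kappa n$.
\end{lemma}
\begin{proof}
Adding points with list $\{0\}$, assume $|A|=n$. After decreasing $\kappa<1$, the usual description of the dual Reed--Solomon code gives $y_av(a)=w(a)/Z_A'(a)$ with $\deg w\leq(1-\kappa)n$. Thus $\phi=w/v$ satisfies $\phi(a)\in\Gamma_a':=Z_A'(a)\Gamma_a$ whenever $v(a)\neq0$. Each $\phi$ comes from at most $\binom{n}{\leq r}L^r=e^{o(n)}$ vectors, so it is enough to count the functions $\phi\neq0$.

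Put $\theta=\kappa/5$ and choose $d\geq2$ with $3Ld^{-\theta/(1+\theta)}<\theta^3$. Let $M$ be a large constant and $N=(1+\theta)dM/\sum_{j<d}j^{-1}$. Consider the exponents $e=(e_0,\dots,e_d)$ with
$$e_0,e_1\leq\theta M,\qquad\sum_{j\geq2}(j-1)e_j\leq N\,,$$
and let $\nu(N)$ be the number of choices of $(e_2,\dots,e_d)$. As $M\to\infty$, comparison with the real simplex shows that $(j-1)e_j$ has mean asymptotic to $N/d$ for $j\geq2$, and that $\nu(N+M)/\nu(N)$ tends to $(1+M/N)^{d-1}\leq e\,d^{1/(1+\theta)}$. So we can fix $M\geq d(d+1)$ such that the mean of $|e|$ is at most $(1+3\theta)M$ and $\nu(N+M)\leq3d^{1/(1+\theta)}\nu(N)$.

We look for $Q=\sum_eQ_e(X)Y_0^{e_0}\cdots Y_d^{e_d}$ with $\deg Q_e<(1-\theta)Mn-(1-\kappa)n|e|$. Since $1-\theta-(1-\kappa)(1+3\theta)\geq\theta$, there are at least $\theta^3M^3\nu(N)n$ unknowns. For each $a\in A$ and $z\in\Gamma'_a$ we require
$$
Q\Big(a+\xi,\ z-\sum_{j=1}^d(-\xi)^jY_j+\xi^{d+1}E,\ Y_1,\dots,Y_d\Big)\equiv0\pmod{\xi^M}\,.
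$$
A monomial $\xi^iE^bY_1^{e'_1}\cdots Y_d^{e'_d}$ occurring here with $i<M$ has $b<M/(d+1)$, $e'_1\leq2\theta M$ and $\sum_j(j-1)e'_j\leq N+M$. There are thus at most $LnM^3\nu(N+M)/d$ linear conditions, and a solution $Q\neq0$ exists.

Write $\phi^{[j]}$ for the Hasse derivatives. The identity $\phi(a)=\sum_j\phi^{[j]}(a+\xi)(-\xi)^j$ shows that $Q(X,\phi^{[0]},\dots,\phi^{[d]})$ vanishes to order $M$ at $n-r$ points or more. Multiplied by a bounded power of $v$, it is a polynomial of degree at most $(1-\theta)Mn+o(n)$. Hence it is zero.

Among the nonzero partial derivatives of $Q$ in the variables $Y$ that vanish at $(\phi^{[j]})_j$, take one of the highest order, $Q^*$. It involves some $Y_j$; take $j$ largest. As $p$ is large, $\Sigma=\partial Q^*/\partial Y_j$ is nonzero, and so it does not vanish at $\phi$. Differentiating $Q^*=0$ repeatedly gives, for $i<n\leq p$,
\begin{equation}\label{eq:jets}
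\phi^{[i]}=(N_i/\Sigma^{2i})(\phi^{[0]},\dots,\phi^{[j]})\,,
\end{equation}
where $N_i\in\F_p(X)[Y_0,\dots,Y_j]$ has degree $O(n)$ and depends only on $Q^*$ and $i$.

Now write $\phi=w/v$ in lowest terms, with $\deg w=d_1$ and $\deg v=d_2$, so that $d_1+d_2<n$. Ask for $\tilde v\in\F_p(X)[\xi]$ of degree at most $d_2$ such that $\tilde v(\xi)\phi(X+\xi)$ has no terms of degree $d_1+1,\dots,d_1+d_2$. Cross-multiplying shows that the solutions are the scalar multiples of $v(X+\xi)$. By Cramer's rule, the coefficients of $v(X+\xi)$ and $w(X+\xi)$ are therefore, up to a common nonzero factor, fixed polynomials of degree at most $n$ in $\phi^{[0]},\dots,\phi^{[n-1]}$.

Set $\xi=a-X$ and use \eqref{eq:jets}. For given $(Q^*,d_1,d_2)$, each condition $\phi(a)=z$, $z\in\Gamma'_a$, becomes the vanishing at $(\phi^{[0]},\dots,\phi^{[j]})$ of a fixed polynomial of degree $O(n^2)$ over $\F_p(X)$. The zero pattern of these polynomials gives at least $n-r$ values of $\phi$, and so it determines $\phi$. There are $O(n^2)$ choices of $(Q^*,d_1,d_2)$, and Lemma~\ref{lem:tools}(b) leaves $n^{O(1)}$ functions.
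\end{proof}

Vectors of linear order arise from biased polynomial phases. Let $T\subseteq A$ and $P=(P_a)\in\Qc_s^A$, with $P_a=0$ on $T$. Define $\bias_T(P)$ as the maximum of $|\E_{f\in\mathcal C}\,\chi(\sum_aP_a(f(a)))|$ over the cosets $\mathcal C$ of $Z_T\Pc_{k-|T|}$ in $\Pc_k$. The following is a form of Weyl's inequality, proved by an analogue of Davenport's shrinking argument \cite{Dav}.

\begin{lemma}\label{lem:weyl}
For each $s$ there is a $C_s\geq1$ with the following property. Fix $\epsilon>0$, and suppose that $C_s|T|\leq k/2$ and $\bias_T(P)\geq\epsilon^n$, where $P_a(x)=\sum_{j=1}^sy^{(j)}_ax^j$. Then $Z_T^{s!}y^{(j)}$ has order $jk-C_s|T|$ for every $j$.
\end{lemma}
\begin{proof}
First let $\lambda$ be a linear functional on $\F_p[X]$, let $l\geq k/3$ and $1\leq j\leq s$, and let $F(u)$ be $\lambda(u^j)$ plus a polynomial function of lower degree on $\Pc_l$. Suppose that $|\E\chi(F)|\geq\epsilon^n$. Put
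$$\beta(l_1,\dots,l_j)=\E_{u_i\in\Pc_{l_i}}\chi(\lambda(u_1\cdots u_j))\,.$$
This is the probability that $\lambda$ vanishes on $u_1\cdots u_{j-1}\Pc_{l_j}$. Weyl differencing gives $\beta(l,\dots,l)\geq\epsilon^{2^{j-1}n}$. Choose $b=O(n/\log n)$ with $jp^{-b}<\epsilon^{2^{j-1}n}$.

When the other variables are fixed, the average over $(u_i,u_j)$ is $p^{-\mathrm{rank}}$ of a Hankel matrix. By Lemma~\ref{lem:tools}(c), lowering $l_i\leq l_j$ while keeping $l_i+l_j$ fixed cannot decrease $\beta$. Hence $\beta(b,\dots,b,jl-(j-1)b)>jp^{-b}$, which exceeds the probability that one of $u_1,\dots,u_{j-1}$ is zero. So there is a $v\neq0$ with
\begin{equation}\label{eq:top}
\deg v\leq jb\quad\text{and}\quad\lambda(v\Pc_{jl-jb})=0\,.
\end{equation}

For $j=s,\dots,1$ we now find a coset of $w_j\Pc_{l_j}$ in $\Pc_k$ on which the mean of $\chi(\sum_{i\leq j}\langle y^{(i)},f^i\rangle)$ has modulus at least $\epsilon^n$. Here $w_j$ is $Z_T^{s!/j!}$ times a nonzero polynomial of degree $o(n)$, and $l_j\geq k-O_s(|T|)-o(n)$. For $j=s$ this is the hypothesis.

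Given the coset for $j$, apply \eqref{eq:top} to $\lambda(u)=\langle y^{(j)},w_j^ju\rangle$ and put $w_{j-1}=w_j^jv$. Then $y^{(j)}$ is orthogonal to $w_{j-1}\Pc_{jl_j-jb}$, which gives the assertion about $y^{(j)}$. Let
$$l_{j-1}=\min\{l_j-\deg w_{j-1},\ jl_j-jb-(j-1)k\}\,.$$
Our coset splits into cosets of $w_{j-1}\Pc_{l_{j-1}}$. If $f$ and $\tilde f$ lie in the same one, then $f^j-\tilde f^j\in w_{j-1}\Pc_{jl_j-jb}$. So $\langle y^{(j)},f^j\rangle$ is constant on each of them, and one of them serves for $j-1$. Taking $C_s$ large keeps every $l_j$ above $k/3$.
\end{proof}

\begin{lemma}\label{lem:split}
Fix $s$ and $\eta>0$. There is an $L$ such that the following holds for every bounded $g$. At most $2/\eta^2$ polynomials $P\in\Qc_s$ have $|\hat g(P)|\geq\eta$. Moreover, there is a function
$$g^\sharp=\sum_{P\in\Gamma}\omega_P\,\hat g(P)\chi(P),\qquad0\in\Gamma\subseteq\Qc_s,\quad|\Gamma|\leq L,\quad0\leq\omega_P\leq\omega_0=1,$$
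with $|g^\sharp|\leq1+o(1)$ and $\|g-g^\sharp\|_s\leq\eta+o(1)$.
\end{lemma}
\begin{proof}
Let $P_1,\dots,P_t$ be the polynomials with $|\hat g(P_i)|\geq\eta$. Cauchy--Schwarz and Weil's bound give $(t\eta)^2\leq t+t^2s/\sqrt p$, so $t\leq2/\eta^2$. The sets $\mathcal F_J=\{\sum_ic_iP_i:c_i\in\mathbb Z,\ |c_i|\leq J\}$ have size at most $(2J+1)^t$. Hence $|\mathcal F_{J+1}|\leq(1+\eta)|\mathcal F_J|$ for some $J=O(1)$. Put $\mathcal F=\mathcal F_J$, $\Gamma=\mathcal F-\mathcal F$ and $\omega_P=|\mathcal F\cap(\mathcal F+P)|/|\mathcal F|$. Then $\omega_{P_i}\geq1-\eta$, and
$$g^\sharp(x)=\E_y\,g(y)\,\frac1{|\mathcal F|}\Big|\sum_{P\in\mathcal F}\chi(P(x)-P(y))\Big|^2.$$
By Weil's bound, this nonnegative kernel has mean $1+o(1)$ in $y$, and the coefficient of $g-g^\sharp$ at any $P\in\Qc_s$ is $(1-\omega_P)\hat g(P)+o(1)$.
\end{proof}

The next lemma is the central step. An argument of Gowers \cite{Gow} shows that certain coefficients depend on a shift in an approximately additive way. We use Lemma~\ref{lem:few} to make the dependence exactly affine. The chain rule argument is a simple case of the fibring inequality of \cite{GMT,GGMT}.

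\begin{lemma}\label{lem:rigid}
Fix $d\geq1$ and $\kappa,\epsilon,\eta,\delta>0$. Let $W=Z_B\Pc_m$, where $B\cap A=\emptyset$ and $m\geq\kappa n$, and let $\Omega\subseteq W$ have relative size at least $\epsilon^n$. For $a\in A$ let $w_a\in\F_p^*$, let $g'_a,g''_a$ be bounded, and for $t\in\F_p$ let $P_{a,t}\in\Qc_d$ have coefficient $c_a(t)$ at $x^d$. Suppose that, for every $h\in\Omega$, the vector $(w_ac_a(h(a)))_a$ has order $\kappa n$ and, for all $a$,
\begin{equation}\label{eq:corr}
\big|\E_x\,g'_a(x+h(a))\,g''_a(x)\,\chi(-P_{a,h(a)}(x))\big|\geq\eta\,.
\end{equation}
Then there are a dense $\Omega'\subseteq\Omega$, a set $T$ of at most $2\delta n$ points, and $\alpha_a,\beta_a\in\F_p$, such that $c_a(h(a))=\alpha_ah(a)+\beta_a$ for all $h\in\Omega'$ and $a\in A\setminus T$.
\end{lemma}
\begin{proof}
Assume $\delta\leq\kappa/2$, define $\tau$ by $4\tau^\delta=\epsilon$, and put $D_a=\{h(a):h\in\Omega\}$. Let $D\subseteq D_a$ have size at least $\tau p$. For suitable unimodular numbers $\zeta_t$, the function $\Phi(x,y)=1_D(y-x)\zeta_{y-x}\chi(-P_{a,y-x}(x))$ satisfies $\E\,g'_a(y)g''_a(x)\Phi(x,y)\geq\tau\eta$. Two applications of Cauchy--Schwarz give
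$$\E\,\Phi(x,y)\overline{\Phi(x,y')\Phi(x',y)}\Phi(x',y')\geq(\tau\eta)^4.$$
Fix the differences $t_1=y-x$, $t_2=y'-x$, $t_3=y-x'$, $t_4=y'-x'$, which satisfy $t_1+t_4=t_2+t_3$. By Weil's bound, the average over $x$ is $o(1)$ unless $c_a(t_1)+c_a(t_4)=c_a(t_2)+c_a(t_3)$. So Lemma~\ref{lem:tools}(d) applies to the graph of $c_a$ over $D$, with a constant $K$. Using it repeatedly, we partition the graph over $D_a$ into at most $K$ sets as in that lemma and a remainder of fewer than $\tau p$ points.

Any $m$ values of a uniform $h\in W$ on $A$ are independent and uniform. Hence the proportion of $h\in W$ that fall in at least $\delta n$ remainders is at most $2^n\tau^{\delta n}\leq\epsilon^n/2$. Discard these, and pass to a dense subset, still called $\Omega$, on which the part containing $(h(a),c_a(h(a)))$ is a fixed $\Gamma_a$ for each $a$. Delete from $A$ the set $T_1$ of points where this part is the remainder, and multiply $w_a$ by $Z_{T_1}(a)$. Since $|T_1|<\delta n$, the vectors keep order $\kappa n/2$.

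For $h$ uniform in $\Omega$, let $X^{(1)}$ consist of the points $(h(a),c_a(h(a)))\in\F_p^2$, $a\in A$, followed by $h$ itself. Let $X^{(j)}$ be the sum of $j$ independent copies. As $\Gamma_a$ is a graph, a subset $Y$ of a vertical line has $|Y+\Gamma_a|=|Y||\Gamma_a|$. So vertical lines meet $j\Gamma_a$ in at most $K^{j+1}$ points. By Lemma~\ref{lem:few}, for fixed $j$ the last component of $X^{(j)}$ leaves only $e^{o(n)}$ possibilities for the others. Therefore
$$m\log p-O(n)\leq H(X^{(1)})\leq H(X^{(j)})\leq m\log p+o(n)\,.$$
Put $\gamma=\min(\epsilon_0,\frac1{24}\log2)$. Running over powers of two, we find a constant $J$ and a $j\leq J$ such that two independent copies $X,X'$ of $X^{(j)}$ satisfy
$$H(X+X')-H(X)\leq\gamma\delta n/2\,.$$

Call $a$ \emph{bad} if $\Gamma_a$ cannot be covered by $2K^{J+1}$ non-vertical lines. Suppose that there are $b=\lceil\delta n\rceil$ bad points, and put their coordinates first. For $i\leq b$, let $U_i$ and $U'_i$ have the laws of $X_i$ and $X'_i$ conditioned on the values of $X_{<i}$ and $X'_{<i}$. The chain rule, and the fact that conditioning reduces entropy, give
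$$\sum_{i\leq b}\E\,\mathrm d(U_i,-U'_i)\leq H(X+X')-H(X)\leq\gamma b/2\,,$$
since the remaining block of coordinates contributes a nonnegative term. Also, $\Omega$ is dense and $b\leq m$, so $\sum_{i\leq b}\E H(U_i)\geq b\log p-O(n)$, whereas always $H(U_i)\leq\log(K^Jp)$. By Markov's inequality, for some $i$ and some conditioning the variable $U=U_i$ satisfies both $\mathrm d(U,-U_i')\leq\gamma$ and $H(U)\geq\frac12\log p$.

Lemma~\ref{lem:tools}(e) gives a subgroup $V\subseteq\F_p^2$ with
$$2\,\mathrm d(U,U_V)=H(U\bmod V)+\big(\log|V|-H(U\mid U\bmod V)\big)\leq\log2\,.$$
Both summands are nonnegative. Thus $|H(U)-\log|V||\leq\log2$, so $V$ is a line, and some translate of $V$ contains at least $p/2$ points of the support of $U$. This support lies in $j\Gamma_a$, where $a$ is the $i$-th bad point. Since $|(j+1)\Gamma_a|\leq K^{J+1}p$, the set $\Gamma_a$ meets at most $2K^{J+1}$ translates of $V$. They are not vertical, because $\Gamma_a$ is a graph with at least $p/K$ points. This contradicts the choice of $a$.

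So fewer than $\delta n$ points are bad. Let $T$ consist of these points and $T_1$. Pigeonholing on the line that contains $(h(a),c_a(h(a)))$ for each $a\notin T$ gives $\Omega'$.
\end{proof}

We can now carry out the iteration.

\begin{lemma}\label{lem:inverse}
Fix $s\geq0$ and $\epsilon,\delta\in(0,1)$. There is an $\eta>0$ such that, if $|A|\leq(1+s/2)k$, the $g_a$ are bounded and $|\Lambda_A(g)|\geq\epsilon^n$, then $\|g_a\|_s\geq\eta$ for all but at most $\delta n$ points $a$.
\end{lemma}
\begin{proof}
If $|A|\leq k$, then $\Lambda_A(g)=\prod_a\E g_a$ and $\eta=\epsilon^{1/\delta}$ works. This settles $s=0$. Assume the lemma for $s$, and let $k<|A|\leq(1+(s+1)/2)k$.

Put $m=\lfloor k/(4s+4)\rfloor$, and decrease $\delta$ so that $\delta n+1\leq m$. Let $B\subseteq A$ have size $k-m$, and put $A'=A\setminus B$ and $W=Z_B\Pc_m$. It is enough to prove the conclusion on $A'$, with $\eta$ independent of $B$, because $A'$ can be made to contain any $m$ given points. Below, $\delta_1>0$ is a constant small enough in terms of $\delta$, $R$ and $s$.

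Write $\Delta_hg_a(x)=g_a(x+h(a))\overline{g_a(x)}$. The codewords in $W$ vanish on $B$, so Cauchy--Schwarz gives
$$
|\Lambda_A(g)|^2\leq\E_f\Big|\E_{h\in W}\prod_{a\in A'}g_a(f(a)+h(a))\Big|^2=\E_{h\in W}\Lambda_{A'}(\Delta_hg)\,.
$$
Hence $|\Lambda_{A'}(\Delta_hg)|\geq\epsilon_1^n$ on a dense set $\Omega\subseteq W$, where $\epsilon_1=\epsilon^2/2$.

The induction hypothesis applies to $A'$. Let $\eta_1$ be its constant for $(\epsilon_1/12,\delta_1)$. For $h\in\Omega$, split each $\Delta_hg_a$ by Lemma~\ref{lem:split} with parameter $\eta_1/2$. Expand $\Lambda_{A'}(\Delta_hg)$ according to the set $T$ of points at which the part $\Delta_hg_a-(\Delta_hg_a)^\sharp$ is taken. All factors have modulus at most $3$, so the terms with $|T|>\delta_1n$ total at most $(\epsilon_1/2)^n$ in modulus. Expanding the remaining terms into phases, we find $T$ with $|T|\leq\delta_1n$, and $P$, such that
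$$\bias_T(P)\prod_{a\in A'\setminus T}|\widehat{\Delta_hg_a}(P_a)|\geq\epsilon_2^n$$
for a constant $\epsilon_2>0$. Lemma~\ref{lem:weyl} applies to $P$. After adding at most $\delta_1n$ points to $T$, every remaining factor in the product is at least $\eta_2=\epsilon_2^{1/\delta_1}$.

Given $a\notin T$ and $h(a)$, there are then at most $2/\eta_2^2$ possibilities for $P_a$. Number them, and pigeonhole on these numbers and on $T$. After shrinking $\Omega$, the set $T$ is independent of $h$, and $P_a=P_{a,h(a)}$ depends only on $a$ and $h(a)$. We have reached the case $d=s$ of the following statement.

\smallskip
\noindent$(*_d)$ There are a dense $\Omega\subseteq W$, a set $T$ with $|T|\leq2(s-d+1)\delta_1n$, bounded functions $g'_a\in g_a\chi(\Qc_{s+1})$ and $g''_a$, and polynomials $P_{a,t}(x)=\sum_{j=1}^dc_{a,j}(t)x^j$ with the following properties. For every $h\in\Omega$, inequality \eqref{eq:corr} holds with $\eta_2$ on $A'\setminus T$, and for $1\leq j\leq d$ the vector
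$$y^{(j)}(h)=\big(Z_T(a)^{s!}c_{a,j}(h(a))\big)_{a\in A'}$$
has order $jk-2(s-d+1)m$.
\smallskip

We show that $(*_d)$ implies $(*_{d-1})$ for $d\geq1$. The order of $y^{(d)}(h)$ is at least $k/2$, so Lemma~\ref{lem:rigid} applies on $A'\setminus T$. After shrinking $\Omega$ and adding at most $2\delta_1n$ points to $T$, we have $c_{a,d}(h(a))=\alpha_ah(a)+\beta_a$ off $T$. Enlarging $T$ lowers the orders by at most $2s!\,\delta_1n\leq m$. So $y^{(j)}(h)$ now has order $jk-l$, where $l=(2(s-d)+3)m$.

Since $\Omega$ is dense, two of its elements lie in one coset of $Z_B\Pc_b$, for some $b=O(n/\log n)$. Subtracting their vectors $y^{(d)}$ shows that $Z_T^{s!}Z_B\alpha$ has order $dk-l$. For $h\in W$ and $1\leq j<d$, the polynomial $h^{d+1-j}/Z_B$ has degree less than $(d-j)k+m$. Hence $Z_T^{s!}h^{d+1-j}\alpha$ has order $jk-l-m$, which is the order required in $(*_{d-1})$. Now subtract from $P_{a,t}(x)$ the polynomial
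$$\frac{\alpha_a}{d+1}\left((x+t)^{d+1}-x^{d+1}-t^{d+1}\right)+\beta_ax^d\,,$$
and absorb its phase into $g'_a(x+t)$, $g''_a(x)$ and a unimodular constant. The coefficient of $x^d$ vanishes for all pairs $(a,t)$ that matter, and the coefficient of $x^j$ changes by a fixed multiple of $\alpha_at^{d+1-j}$. This proves $(*_{d-1})$.

Finally, $(*_0)$ says that $|\E_xg'_a(x+t)g''_a(x)|\geq\eta_2$ for $a\notin T$ and $t\in D_a=\{h(a):h\in\Omega\}$. As $\Omega$ is dense and any $m$ values on $A'$ are independent, there is a constant $\tau>0$ with $|D_a|\geq\tau p$ for all but $\delta_1n$ points. At these points, Parseval's identity gives $\|g'_a\|_1^2\geq\tau\eta_2^2$, where $\|\cdot\|_1$ is the largest ordinary Fourier coefficient. So $\|g_a\|_{s+1}\geq\sqrt\tau\eta_2$ on $A'$, with at most $(2s+3)\delta_1n\leq\delta n$ exceptions.
\end{proof}

Our main result follows. As in \cite{BDIR,SW1}, the final saving comes from the fact that a nontrivial phase cannot be nearly constant on a large subset of a prime field.

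\begin{theorem}\label{thm:main}
For all $R,\rho\in(0,1)$ there are $c>0$ and $n_0$ with the following property. Let $p$ be a prime, let $A\subseteq\F_p$ have size $n\geq n_0$, and let $Rn\leq k\leq n$. If the sets $S_a\subseteq\F_p$ have densities $\rho_a\geq\rho$, then
$$
\Big|\Pr_{f\in\Pc_k}\big[f(a)\in S_a\text{ for all }a\in A\big]-\prod_{a\in A}\rho_a\Big|\leq e^{-cn}\prod_{a\in A}\rho_a\,.
$$
\end{theorem}
\begin{proof}
Let $g_a$ be the indicator of $S_a$, so that the probability is $\Lambda_A(g)$. Put $s=\lceil2/R\rceil$ and $\theta=\rho/(5s)$. A nonzero $P\in\Qc_s$ takes each value at most $s$ times. So $P(x)/p$ lies within $\theta$ of a given point of $\mathbb R/\mathbb Z$ for at most $s(2\theta p+1)\leq|S_a|/2$ values of $x$. It follows that
\begin{equation}\label{eq:gain}
|\hat g_a(P)|\leq\mu\rho_a,\qquad\mu=\frac{1+\cos2\pi\theta}2<1\,.
\end{equation}
Choose $\delta>0$ so small that $C_s\delta\leq R/2$ and $\binom n{\leq\delta n}(3/\rho)^{\delta n}\leq\mu^{-Rn/4}$. Let $\eta$ be given by Lemma~\ref{lem:inverse} for $(s,\rho/12,\delta)$. Apply Lemma~\ref{lem:split} with parameter $\eta/2$, and centre each phase, to write
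$$g_a=\rho_a+\sum_{P\in\Gamma_a\setminus\{0\}}b_{a,P}\big(\chi(P)-\E\chi(P)\big)+g^\flat_a\,.$$
Here $|\Gamma_a|\leq L$, $|b_{a,P}|\leq\mu\rho_a$ by \eqref{eq:gain}, and $\E g^\flat_a=0$. By Weil's bound, $g^\flat_a=g_a-g_a^\sharp+o(1)$. Hence $\|g^\flat_a\|_s<\eta$, and both $g_a^\flat$ and $g_a-g_a^\flat$ have modulus at most $3$.

Expand $\Lambda_A(g)$ according to the set $T$ of points where $g_a^\flat$ is taken. By Lemma~\ref{lem:inverse}, the sets with $|T|>\delta n$ contribute at most $2^n(\rho/4)^n\leq2^{-n}\prod_a\rho_a$ in modulus.

Fix $T$ with $|T|\leq\delta n$, and expand further according to the set $U$ of points where a centred phase is taken. The term $T=U=\emptyset$ is $\prod_a\rho_a$. The terms with $0<|T|+|U|\leq k$ vanish, because any $k$ values of $f$ are independent and uniform. In all other terms $|U|\geq k/2$.

In these last terms, multiply out the differences $\chi(P)-\E\chi(P)$ and collect equal tuples $P\in\prod_{a\notin T}\Gamma_a$. The coefficient of each tuple has modulus at most $\mu^{k/2}(1+Ls/\sqrt p)^n\prod_{a\notin T}\rho_a$. Conditioning on the values of $f$ on $T$, we bound their total by
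$$e^{o(n)}\mu^{k/2}(3/\rho)^{|T|}\prod_{a\in A}\rho_a\ \sum_P\bias_T(P)\,.$$
The tuples with $\bias_T(P)<L^{-n}$ contribute at most $1$ to the last sum. Every other tuple is determined by its $s$ vectors $Z_T^{s!}y^{(j)}$, which have order $k/2$ by Lemma~\ref{lem:weyl}. By Lemma~\ref{lem:few}, there are $e^{o(n)}$ such tuples. Summing over $T$, the relative error is at most $2^{-n}+e^{o(n)}\mu^{Rn/4}$.
\end{proof}

\section{New bounds on the worst-case value}

Theorem~\ref{thm:main} shows that the probability of a perfect solution is positive, which proves \eqref{eq:new}.

\begin{corollary}\label{cor:RS}
Fix $R,\rho\in(0,1)$. Every sufficiently long Reed--Solomon code of rate at least $R$ over a prime field has $\OPT=1$ at density $\rho$.
\end{corollary}

Theorem~\ref{thm:cover} gives a bound for all MDS codes and all lengths.

\begin{corollary}\label{cor:MDS}
Let $C\subseteq\F_p^n$ be a linear MDS code of dimension $k=Rn$, and let $S_1,\dots,S_n$ be nonempty lists. If
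\begin{equation}\label{eq:CD}
\sum_{i=1}^n(|S_i|-1)\geq p(n-k)-1\,,
\end{equation}
then $C$ meets $S_1\times\dots\times S_n$. Moreover, $\OPT\geq\min\{1,\,R+\rho-1/p-1/n\}$.
\end{corollary}
\begin{proof}
Suppose that every codeword violates at least $t\geq1$ constraints. Theorem~\ref{thm:cover} with $B_i=\F_p\setminus S_i$ gives
$$pt\leq p(n-k+1)-2-\sum_i(|S_i|-1)\,.$$
Both claims follow.
\end{proof}

For $n=k+1$, condition \eqref{eq:CD} is the one given by the Cauchy--Davenport theorem, and intervals show that it is sharp. At density $1/2$, Corollary~\ref{cor:MDS} asymptotically gives perfect solutions for $R>1/2$, compared with \eqref{eq:sw} and \eqref{eq:hy}. It beats the semicircle law for $2/5<R<1$. Table~\ref{tab} lists some values.

\begin{table}[ht]
\caption{Asymptotic lower bounds on $\OPT$ over prime fields for $\rho=1/2$, rounded down.}\label{tab}
\centering
\begin{tabular}{|c|c|c|c|}
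\hline
$R$ & Equation \eqref{eq:scl} & Corollary \ref{cor:MDS} (MDS) & Corollary \ref{cor:RS} (Reed--Solomon)\\
\hline
0.1 & 0.7179 & 0.6 & 1\\
0.2 & 0.8000 & 0.7 & 1\\
0.3 & 0.8570 & 0.8 & 1\\
0.4 & 0.9000 & 0.9 & 1\\
0.5 & 0.9330 & 1 & 1\\
0.6 & 0.9582 & 1 & 1\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The question in \cite{SW1} is posed for all finite fields, and we have treated only prime ones. Some restriction is necessary in Corollary~\ref{cor:RS}: in characteristic $2$ there are instances of density $1/2$ with no perfect solution at every rate below $1$, see \cite{HY}. Our proofs give no efficient algorithm for finding a solution, and we have not estimated $n_0$.
\end{remark}

We do not know the value of $\OPT$ for the worst MDS code when $R+\rho<1$. We also ask whether Theorem~\ref{thm:cover} extends to arbitrary linear forms. Must some point remain uncovered whenever $\sum_{i\in J}(|B_i|+1)\leq p\operatorname{rank}\{\ell_i:i\in J\}$ for every $J$? A positive answer would imply DeVos's choosability conjecture, discussed in \cite{NPT}.

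\end{document}
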